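\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\parag}[1]{\par\vspace{2mm}\noindent{\bf #1} }
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\pts}{\mathcal P}
\newcommand{\lines}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Classification of Sharp Szemer\'edi--Trotter Constructions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the inverse Szemer\'edi--Trotter problem for $n$ points and $n$ lines in the real plane. Up to constant factors and a projective transformation, a configuration with $\Omega(n^{4/3})$ incidences is obtained by letting the homogeneous coordinates of the points and lines range over boxes in the ring of integers of a number field of bounded discriminant. Conversely, all these configurations are sharp. As an application, every sharp example has $\Omega(n)$ of its points on $O(\sqrt n)$ lines.
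\end{abstract}

\section{Introduction}

The balanced case of the Szemer\'edi--Trotter theorem \cite{ST} is the following bound.

\begin{theorem}{\bf (Szemer\'edi and Trotter)}
A set $\pts$ of $n$ points and a set $\lines$ of $n$ lines in $\RR^2$ have $I(\pts,\lines)=O(n^{4/3})$ incidences.
\end{theorem}

The \emph{inverse problem} asks for a description of the \emph{sharp examples}, those with $\Omega(n^{4/3})$ incidences. The examples of Erd\H os and Elekes \cite{El} are integer grids, and Sheffer and Silier \cite{SS} found a family of grids joining the two. Guth and Silier \cite{GS} discovered that $\ZZ$ can be replaced by $\ZZ[\sqrt k]$, and pointed out that a transcendental number cannot play the role of $\sqrt k$. Currier \cite{C1,C2} extended their construction to all number fields.

Much less has been proved in the other direction. Dasu, Sheffer and Shen \cite{DSS} settled the case where $\pts$ is a section of the integer lattice, and \cite{SS} has partial results for Cartesian products. For arbitrary sharp examples, Solymosi \cite{So} found small complete subconfigurations, Katz and Silier \cite{KS} studied the cell decompositions, and Currier, Solymosi and Yu \cite{CSY} showed that a positive fraction of the configuration has boundedly many degrees of freedom. We give a complete description, with no assumption on $\pts$ or $\lines$.

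\parag{Boxes.}
Let $K\subset\RR$ be a number field of degree $d$ with ring of integers $\OO$. Let $\OO(a)$ be the set of elements of $\OO$ all of whose conjugates have absolute value at most $a^{1/d}$. For $a\ge1$ it has $\Theta(a)$ elements. Choose $a_i,b_i\geq1$ with
\[
a_1a_2a_3=m,\qquad a_1b_1=a_2b_2=a_3b_3=m^{2/3}.
\]
The corresponding \emph{box of size $m$ over $K$} is the following configuration in the real projective plane:
\begin{align*}
&\text{the points }(x_1:x_2:x_3)&&\text{with }x_i\in\OO(a_i),\\
&\text{the lines }y_1X_1+y_2X_2+y_3X_3=0&&\text{with }y_i\in\OO(b_i).
\end{align*}
The Cartesian products mentioned above correspond to $a_3=1$.

\begin{theorem}\label{th:box}
For fixed $K$ and large $m$, every box of size $m$ over $K$ has $O(m)$ points, $O(m)$ lines and $\Omega(m^{4/3})$ incidences.
\end{theorem}

\parag{The inverse theorem.}
Our main result says that there are no other sharp examples.

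\begin{theorem}\label{th:main}
For every $\eps>0$ there is a constant $C$ with the following property. Given $n$ points and $n$ lines in $\RR^2$, all but $\eps n^{4/3}$ of their incidences belong to a union of at most $C$ projective images of boxes. Each box has size at most $Cn$ and is defined over a number field whose degree and absolute discriminant are at most $C$.
\end{theorem}

Thus a configuration is sharp if and only if it shares $\Omega(n^{4/3})$ incidences with a projective image of such a box. We do not make $C$ explicit, and we do not treat the case where the numbers of points and lines have different orders of magnitude.

\parag{Application to collinear points.}
Averaging shows that a sharp example has $\Omega(n^{1/3})$ collinear points. The classification gives the true order, which is attained by the square grid.

\begin{corollary}\label{cor:lines}
If $n$ points and $n$ lines in $\RR^2$ have $\Omega(n^{4/3})$ incidences, then $\Omega(n)$ of the points can be covered by $O(\sqrt n)$ lines.
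\end{corollary}

\parag{Outline of the proof.}
Section~\ref{sec:cells} shows that much of a sharp example can be built with a ruler from $O(1)$ points in $O(\log\log n)$ rounds. Section~\ref{sec:reduction} shows that a sharp example cannot collapse partially modulo a place unless the residue characteristic is small. In Section~\ref{sec:field} we apply both facts to the function field of a deformation of the example. We find that cross ratios of neighboring points cannot move, and this produces a number field. In Section~\ref{sec:linear} we apply them to the primes of that field, and obtain homogeneous coordinates in which neighboring collinear points satisfy one of finitely many linear relations. Freiman's theorem then produces the box in Section~\ref{sec:proof}.

Several ideas are borrowed. Repeated bisection comes from \cite{PST}, the use of a removal lemma inside small cells from \cite{So}, and interpolation through a random sample from \cite{GK}. Spreading rigidity outward from cells appears in \cite{CSY}. Heights and valuations have also been used recently to bound unit distances \cite{OA}.

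\section{Background}

We write $X\lesssim Y$ for $X=O(Y)$ and $X\approx Y$ for $X=\Theta(Y)$. Implied constants may depend on the constants in the hypotheses. They do not depend on the auxiliary parameters $R,T,w,b$ unless we say so. The main parameter $N=n^{1/3}$ is large in terms of all constants.

A \emph{flag} is an incident point-line pair, and a \emph{system} is a finite set of flags. The points and lines of a system are those occurring in its flags. The \emph{degree} of a point or line is the number of flags in which it occurs.

\begin{theorem}{\bf (Lewko \cite{Le}; see also \cite{MX})}\label{th:lewko}
In a plane over a field of characteristic $q$, any $m$ points and $n$ lines have $O((mn)^{2/3}+m+n+mn/q)$ incidences. In characteristic zero we read $1/q$ as $0$.
\end{theorem}

In characteristic zero this has two standard consequences, for $a,b,k$ larger than an absolute constant. We also use their duals.
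\begin{itemize}
\item[(S1)] A nonempty system whose lines have average degree at least $a$ and whose points have average degree at least $b$ has $\Omega(a^2b)$ points and $\Omega(a^2b^2)$ flags.
\item[(S2)] A set of $r$ points has $O(r^2/k^2+r)$ incidences with the lines containing at least $k$ of them.
\end{itemize}

\begin{theorem}{\bf (Pach, Shahrokhi and Szegedy \cite{PSS})}\label{th:bisect}
For a graph, let $Q$ be the crossing number plus the sum of the squares of the degrees. Deleting $O(\sqrt Q)$ edges separates the graph into two parts, each with at most $2/3$ of the vertices.
\end{theorem}

\begin{theorem}{\bf (Guth and Katz \cite{GK})}\label{th:GK}
Given $L$ lines in $\RR^3$ with at most $B$ in a plane, and $k\ge3$, the number of points on at least $k$ of the lines is $O(L^{3/2}k^{-2}+LBk^{-3}+Lk^{-1})$.
\end{theorem}

\begin{theorem}{\bf (Raz, Sharir and de Zeeuw \cite{RSZ})}\label{th:RSZ}
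Any $m$ points on an irreducible curve of degree $D\ge4$ in $\CC^2$ form at most $D^{O(1)}m^{11/6}$ collinear triples of distinct points.
\end{theorem}

The dependence on $D$ is polynomial because \cite[Section 6]{RSZ} obtains the bound by applying \cite[Theorems 1.1 and 1.2]{RSZ}, which are polynomial in the degree, to a projection of the variety of collinear triples. That variety has degree $O(D^3)$.

We use the graph removal lemma \cite{CF}: a graph with $O(m)$ vertices and $\Omega(m^2)$ edge-disjoint copies of $K_4$ has $\Omega(m^4)$ copies of $K_4$. We also use the Pl\"unnecke--Ruzsa inequalities, the Balog--Szemer\'edi--Gowers theorem and Freiman's theorem \cite{TV}. We need the last in its highly proper form \cite{TV2}.

\begin{theorem}{\bf (Freiman)}\label{th:freiman}
Let $A\subset\RR^3$ be finite with $|A+A|\lesssim|A|$, and let $s$ be a constant. There are $r=O(1)$, a homomorphism $\psi:\ZZ^r\to\RR^3$ and a set $Q=\prod_{i\le r}[-N_i,N_i]$ with $N_i\ge1$, such that $A\subset\psi(Q\cap\ZZ^r)$, $|Q\cap\ZZ^r|\lesssim|A|$, and $\psi$ is injective on $sQ\cap\ZZ^r$.
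\end{theorem}

\parag{Twisted heights.}
Let $K\subset\RR$ be a number field of degree $d$. Choose an $\OO$-lattice $M\subset K^3$, and a Hermitian norm $\|\cdot\|_\sigma$ for each embedding $\sigma:K\to\CC$, compatibly with conjugation. For $0\ne x\in\bigwedge^jK^3$ put $[x]=\prod_\sigma\|\sigma x\|_\sigma/\mathrm N\mathfrak a$, where $\mathfrak a$ is the smallest fractional ideal with $x\in\mathfrak a\bigwedge^jM$. This is unchanged when $x$ is rescaled. Let $\Delta$ be its value on $\bigwedge^3K^3$. The \emph{twisted height} of a point ($j=1$) or a line ($j=2$) represented by $x$ is $H=[x]/\Delta^{j/3}$. The definition is self-dual.

\begin{lemma}\label{lem:heights}
The following statements and their duals hold, with constants depending only on $K$.
\begin{itemize}
\item[(a)] The line through $p$ and $p'$ has height at most $\delta(p,p')H(p)H(p')$, where $\delta\le1$ is the sine of the angle in the norm at the embedding $K\subset\RR$.
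\item[(b)] The points of height at most $X$ are collinear or number $O(X^3)$. If a line $\ell$ contains $k\ge2$ of them, then $H(\ell)\lesssim X^2/k$.
\item[(c)] There are a basis of $K^3$ and $t_i>0$ with $t_1t_2t_3=1$, such that every point has coordinates $x_i\in\OO(CH(p)t_i)$ and every line has coordinates $y_i\in\OO(CH(\ell)/t_i)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is immediate. By the unit theorem and the finiteness of the class number, every point has a representative $x\in M$ with $\max_\sigma\|\sigma x\|_\sigma\lesssim[x]^{1/d}$. A symmetric convex body whose lattice points span the space contains $O(\text{volume}/\text{covolume})$ lattice points. Applying this to $M$, and to its intersection with the plane representing $\ell$, gives (b).

For (c), choose $K$-independent $e_1,e_2,e_3\in M$ successively minimizing $\lambda_i=\max_\sigma\|\sigma e_i\|_\sigma$. Minkowski's second theorem gives $\prod\lambda_i^d\lesssim\Delta$. Comparing with Hadamard's inequality, the $e_i$ generate a sublattice of bounded index, and $\|\sigma(e_1\wedge e_2\wedge e_3)\|_\sigma\approx\lambda_1\lambda_2\lambda_3$ for every $\sigma$. Now use Cramer's rule, with $t_i$ proportional to $\lambda_i^{-d}$.
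\end{proof}

\section{Cells, panels and ruler constructions}\label{sec:cells}

A system is \emph{dense} (at scale $N$) if it has $O(N^3)$ points and lines, all degrees $O(N)$, and $\Omega(N^4)$ flags. It is \emph{regular} if moreover all degrees are $\Omega(N)$. In a regular system only $O(N^2)$ lines can be concurrent, since their other points are distinct.

We assume that no line is vertical. Order the flags on each line from left to right, and the flags at each point by slope. A \emph{cut} is a position between consecutive flags in one of these orders. A set of cuts divides the flags on each line into \emph{line-runs}, and those at each point into \emph{point-runs}. Cuts are kept when we pass to a subsystem. To \emph{prune} is to delete, repeatedly, any run with fewer than $t$ remaining flags. This costs at most $t$ flags per run. For instance, pruning with no cuts turns a dense system into a regular one.

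\begin{lemma}\label{lem:cells}
Let $\Phi$ be dense and $1\le R\le N$.
\begin{itemize}
\item[(a)] The points can be split into $O(N^2/R^2)$ parts of size $O(R^2N)$ so that, after $O(N^4/R)$ cuts, every line-run lies in one part and has at most $R$ flags.
\item[(b)] The flags can be split into \emph{cells} of size $O(R^4)$ so that, after $O(N^4/R)$ cuts, every run lies in one cell.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Theorem~\ref{th:bisect} repeatedly to a graph on $V$ vertices, until all pieces have $O(V/r^2)$ vertices. The pieces whose size lies in $((2/3)^{j+1}V,(2/3)^jV]$ are disjoint, and their values of $Q$ add up to at most that of the graph. By Cauchy--Schwarz, splitting them costs $O((3/2)^{j/2}\sqrt Q)$ edges. After merging small pieces we conclude:
\begin{equation}\label{eq:split}
\text{deleting $O(r\sqrt Q)$ edges leaves $O(r^2)$ parts of size $O(V/r^2)$.}
\end{equation}
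For (a), join consecutive points on each line. Then $Q\lesssim N^6$, and we take $r=N/R$. Shortening the runs takes $O(N^4/R)$ more cuts.

For (b), suppose that the $i$th part contains $n_i$ line-runs. Form the \emph{dual graph} on these runs, joining two of them if they have consecutive flags at a point. Draw it in the dual plane, placing different runs of one line very close together. Each point gives a path, and two paths cross $O(1)$ times. Hence $Q\lesssim(R^2N)^2$. Use \eqref{eq:split} to group the runs into cells of $O(R^3)$ runs. Since $\sum n_i\lesssim N^4/R$, Cauchy--Schwarz bounds the number of new cuts by $\sum_iO(R^2N\sqrt{n_i/R^3})\lesssim N^4/R$.
\end{proof}

\begin{lemma}\label{lem:panels}
Let $\Phi$ be dense, let $w$ be large, let $w^{10}\le T\le N$, and let $O(N^4/T)$ cuts be given. After adding $O(N^4/T)$ cuts and deleting $O(N^4/w)$ flags, we can split the points into \emph{panels} with the following properties. Each line-run, now called a \emph{block}, lies in one panel and has between $T/w$ and $T$ points. Each point has degree at least $N/w$. Each panel $\Pi$ satisfies $w^{-3}T^2N\lesssim|\Pi|\lesssim T^2N$, and for all $U\subset\Pi$,
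\begin{equation}\label{eq:expand}
\sum_{\text{blocks }\beta\subset\Pi}\min(|\beta\cap U|,|\beta\setminus U|)\ge w^{-2}N\min(|U|,|\Pi\setminus U|).
\end{equation}
\end{lemma}

\begin{proof}
Start from Lemma~\ref{lem:cells}(a) with $R=T$. Delete every block with fewer than $T/w$ flags and every point of degree below $N/w$, whenever one appears. This costs $O(N^4/w)$ flags in total. When there is nothing to delete, (S1) gives the bounds on $|\Pi|$. If then \eqref{eq:expand} fails, split $\Pi$ into $U$ and $\Pi\setminus U$, and keep only the larger side of each block. A point is on the smaller side of $O(\log w)$ splits, so all splits together cost $O(N^4w^{-2}\log w)$ flags.
\end{proof}

Run with no cuts and in dual form, this procedure shows that every dense system contains a regular system in which each partition $\lines_1\cup\lines_2$ of the lines satisfies
\begin{equation}\label{eq:global}
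\sum_p\min(\deg_{\lines_1}p,\deg_{\lines_2}p)\gtrsim N\min(|\lines_1|,|\lines_2|).
\end{equation}

We now use many scales at once. Given a dense system and a large constant $R_0$, put $R_k=R_0^{1.1^k}$ for as long as $R_k\le N$. The \emph{$k$-cells} form the common refinement of the partitions of Lemma~\ref{lem:cells}(b) for all $R_j$ with $j\ge k$. The cuts of these partitions number $O(N^4/R_k)$ and define the \emph{$k$-runs}. A \emph{seed} is a set of at least $R_0^{3.9}$ flags in one $0$-cell. One \emph{round} of a ruler construction adds all lines through two known points and all points on two known lines.

\begin{lemma}\label{lem:ruler}
Let $\Phi$ be dense and let $R_0$ be large enough. If disjoint seeds cover half of $\Phi$, then $\Phi$ has a regular subsystem $\Phi'$ such that
\begin{itemize}
\item[(a)] $\Phi'$ can be constructed from one of these seeds in $O(\log\log N)$ rounds;
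\item[(b)] for $k\ge1$, the points of $\Phi'$ on any one $k$-line-run can be constructed from one of these seeds in $O(k)$ rounds.
\end{itemize}
\end{lemma}

\begin{proof}
Consider first a system with $O(R^4)$ flags and all degrees at least $R/w$, where $w\le R^{0.01}$. It has $O(wR^3)$ points. Suppose that $xR^3$ of its lines are known, with $R^{-1/2}\le x\le1$. These lines carry at least $xR^4/w$ flags, and all but $O(wR^3)$ of these flags are at points on two known lines. By Theorem~\ref{th:lewko}, one round produces
\begin{equation}\label{eq:grow}
\Omega(w^{-3/2}x^{1/2}R^3)
\end{equation}
known points. The dual statement also holds.

We construct systems $G_0\supset G_1\supset\cdots$. Each $G_k$ is a disjoint union of \emph{clusters}: sets of at least $R_k^{3.9}$ flags, lying in one $k$-cell, and constructible from one seed in $O(k)$ rounds. The clusters of $G_0$ are the seeds.

Given $G_{k-1}$, put $R=R_k$, $w=R^{0.01}$ and $U=G_{k-1}$, and repeat the following. Prune $U$ so that every nonempty $k$-run has at least $R/w$ flags. Choose a cluster of $G_{k-1}$ that still has a fraction $1/w$ of its flags in $U$. There are at least $R^{3.5}$ such flags, so by Theorem~\ref{th:lewko} they involve at least $R^{2.5}$ points or at least $R^{2.5}$ lines. Apply \eqref{eq:grow} to the part of $U$ in the same $k$-cell. After $O(1)$ rounds we know $R^{2.93}$ of its lines. Remove from $U$ all flags of the cell on these lines. There are at least $R^{3.92}$ of them, and one more round constructs the points of all but $O(R^{3.01})$. Those whose points are constructed form a new cluster.

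When no old cluster can be chosen, discard the rest of $U$. Altogether $O(N^4R_k^{-0.01})$ flags are lost in passing to $G_k$. By construction, the flags of $G_k$ on one $k$-line-run belong to one cluster.

The losses are summable, so the last $G_k$ is dense, and its subsystems satisfy (b). Prune it to a regular system $U$, keeping half of its flags. Some cluster keeps half of its flags, and since $R_k^{1.1}>N$ it supplies $N^{2.5}$ known points or lines. Apply \eqref{eq:grow} to $U$ with $R=N$ and $w=O(1)$. After $O(\log\log N)$ rounds, $\Omega(N^4)$ flags have both their point and their line known. Prune these flags to obtain $\Phi'$.
\end{proof}

\section{Reduction modulo a place}\label{sec:reduction}

Let $\FF$ be a field of characteristic zero with a discrete valuation $v$ of residue characteristic $q$. A lattice $M\subset\FF^3$ over the valuation ring lets us reduce points and lines modulo $v$. Points, or lines, with the same reduction are \emph{congruent} and form a \emph{class}.

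If $p,p'$ have primitive representatives $x,x'\in M$, let $d(p,p')$ be the valuation of $x\wedge x'$. A \emph{ball} of depth $j\ge1$ is an equivalence class of the relation $d\ge j$. Two balls are nested or disjoint. For distinct collinear points $p,p',r,r'$, the cross ratio $\chi=\frac{(p-p')(r-r')}{(p-r)(p'-r')}$ satisfies
\begin{equation}\label{eq:cross}
\begin{split}
v(\chi)&=d(p,p')+d(r,r')-d(p,r)-d(p',r')\\
&=\sum_B\bigl(1_B(p)-1_B(r')\bigr)\bigl(1_B(p')-1_B(r)\bigr),
\end{split}
\end{equation}
where the sum is over the balls of all depths.

Let $\Phi$ be a regular system over $\FF$, and let $c_1>0$ be a small enough constant. We call $M$ \emph{light} if no reduced point lies on the reductions of more than $c_1N^3$ lines of $\Phi$.

\begin{lemma}\label{lem:gap}
If $M$ is light, then every class contains $O((1/q+1/N)^2N^3)$ points or lines of $\Phi$.
\end{lemma}

\begin{proof}
For a reduced point $o$, let $\mu(o)N^3$ be the number of points reducing to $o$, and $\nu(o)N^3$ the number of lines whose reduction passes through $o$. Define $\mu(\lambda),\nu(\lambda)$ dually for a reduced line $\lambda$. A class carries $\Omega(\mu N^4)$ flags, so Theorem~\ref{th:lewko} over $\FF$ gives
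\begin{equation}\label{eq:munu}
\mu\lesssim\nu^2+\nu/N.
\end{equation}
It therefore suffices to show that the largest value $\rho$ of $\nu$ is $O(1/q+1/N)$.

We claim that the following holds for suitable constants $C',c'$, together with its dual. \emph{If $\nu=\nu(\lambda)\ge C'/N$ and $\mu(\lambda)\le c'\nu$, then the points $o\in\lambda$ with $\mu(o)\gtrsim\nu^2$ satisfy $\sum\mu(o)\gtrsim\nu$.} By \eqref{eq:munu}, each of these points has $\nu(o)\gtrsim\nu$.

Indeed, $\Omega(\nu N^4)$ flags have a point reducing into $\lambda$ and a line not reducing to $\lambda$. Suppose that those at $o$ use $n_oN^3$ lines. Each such line meets $\lambda$ once, so $\sum n_o\lesssim1$. By Theorem~\ref{th:lewko} and H\"older's inequality, the points with $\mu(o)\le\eta\nu^2$ account for at most
\[
O\Bigl(N^4\sum(\mu(o)n_o)^{2/3}+N^3\Bigr)=O(\eta^{1/3}\nu N^4+N^3)
\]
of these flags. For a small constant $\eta$ this is less than half, which proves the claim.

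Lightness gives $\nu(o)\le c_1$ for all $o$, and hence $\mu(\lambda)\le c_1$ for all $\lambda$. The claim then shows that $\rho\lesssim c_1$. We may assume that $\rho N$ exceeds a large constant. Then $\mu\lesssim\rho^2$ everywhere, and the claim applies to every reduced point or line with $\nu\approx\rho$.

Start from, say, a line with $\nu=\rho$. It contains $\Omega(1/\rho)$ reduced points with $\mu\approx\rho^2$ and $\nu\approx\rho$. Each of them is on $\Omega(1/\rho)$ reduced lines of the same kind, which gives $\Omega(\rho^{-2})$ distinct lines. Each of these lines again contains $\Omega(1/\rho)$ such points. Since $\sum\mu\lesssim1$, we have found $O(\rho^{-2})$ reduced points and lines with $\Omega(\rho^{-3})$ incidences. Theorem~\ref{th:lewko} over the residue field gives $\rho^{-3}\lesssim\rho^{-8/3}+\rho^{-4}/q$. As $c_1$ is small, $\rho\lesssim1/q$.
\end{proof}

\section{Finding the number field}\label{sec:field}

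\begin{lemma}\label{lem:algebraic}
Every dense system in $\RR^2$ has a dense subsystem and a set of $O(N^4/\log N)$ cuts, such that all cross ratios of four points on a line-run lie in a finite set $\Xi_N$ of real algebraic numbers. The set $\Xi_N$ depends only on $N$ and the implied constants.
\end{lemma}

\begin{proof}
Fix a large constant $R_0$ and prune so that the $0$-runs have $\Omega(R_0)$ flags, keeping half of the system. By (S1), what remains of each $0$-cell is empty or a seed. Let $\Phi$ be the regular system given by Lemma~\ref{lem:ruler}.

\parag{Step 1: a generic deformation.}
Treat the $O(1)$ homogeneous coordinates of the seed of $\Phi$ as variables. The ruler construction expresses each point and line of $\Phi$ as a triple of integer polynomials of degree $(\log N)^{O(1)}$, and each flag gives an equation. Let $V$ be an irreducible component of the solution set over $\overline\QQ$ that contains the actual seed. By B\'ezout's inequality, $V$ has degree $(\log N)^{O(1)}$. For given $N$ there are finitely many possibilities for these polynomials and for $V$. We let $\Xi_N$ be the set of real values of the cross ratios that are constant on one of these components.

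Intersect $V$ with a general linear space and take a component. This gives a curve on which distinct points and lines generically remain distinct, and nonconstant cross ratios remain nonconstant. Let $\FF$ be its function field over $\overline\QQ$, and regard $\Phi$ as a system over $\FF$. There is an integer $h=(\log N)^{O(1)}$, with $h\ge\log N$, that bounds the genus and the heights (degrees) of all points and lines. We reduce at every place using the standard lattice.

Let $S$ be the set of places where this lattice is not light. At such a place, $\Omega(N^9)$ nonconcurrent triples of lines become concurrent. A nonzero determinant vanishes at no more than $3h$ places, so $|S|\lesssim h$. At all other places, classes have size $O(N)$ by Lemma~\ref{lem:gap}.

Apply Lemma~\ref{lem:panels} to the real system, with $T=h^5$ and a constant $w$. Fix a panel $\Pi$. It has $\Theta(T^2N)$ points and $\Theta(TN^2)$ blocks. Join two points of a block by an \emph{edge} if they are congruent at some place outside $S$.

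\parag{Step 2: at a place outside $S$, a class has $O(T^2\sqrt N)$ points in $\Pi$.}
Suppose that $r\lesssim N$ points of $\Pi$ reduce to $o$. Each is in $\Omega(N)$ blocks, of which only $O(r/T)$ have half of their points in the class. Thus $\Omega(rN/T)$ blocks meet the class and have half of their points outside it. They have $f\gtrsim rN$ flags at outside points, and there are $O(f/T)$ of them.

Group these blocks by the reduction of their line. An outside point occurs in only one group, since its reduction and $o$ span one line. If group $i$ has $m_i$ outside points and $n_i\lesssim N$ lines, then it has at most $m_i\sqrt{n_i}+n_i$ flags at those points. Hence $f\lesssim T^2N\sqrt N+f/T$, which gives the bound on $r$.

\parag{Step 3: there are $O(T^2N^2)$ edges.}
Choose $Z\subset\Pi$ by including each point independently with probability $T^5/N$. If $p$ has at least $N$ neighbors, fix $N$ of them, and for each a place outside $S$ where it is congruent to $p$. By Step 2 and Chebyshev's inequality, with probability $1-O(T^{-5})$ at least $T^5/2$ of these neighbors lie in $Z$ and their places are distinct. So we may assume that $|Z|\lesssim T^7$ and that this fails for only $O(N)$ such points $p$.

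By Riemann--Roch and a dimension count, there is a nonzero form $F$ over $\FF$ vanishing on $Z$, of degree $D\lesssim T^{7/2}$ and height $O(Dh)$. By Gauss's lemma its factors also have height $O(Dh)$. If $G$ divides $F$ and $G(p)\ne0$, then $p$ is congruent to a zero of $G$ at only $O(Dh)$ places. Since $Dh=o(T^5)$, every point with $N$ neighbors lies on $F=0$, with $O(N)$ exceptions.

Discard the edges at these exceptions, at the points with fewer than $N$ neighbors, and at the $O(D^2)$ singular points of the reduced curve $F=0$. This removes $O(T^2N^2)$ edges. Each remaining endpoint lies on exactly one component, which is absolutely irreducible because it has a smooth $\FF$-point. By the previous paragraph and Step 2, such a point has $T^{O(1)}\sqrt N$ edges to other components. A component that is a line contains $O(TN)$ edges. Both contributions are negligible.

Finally consider the nonlinear components. After embedding $\FF$ in $\CC$, Theorem~\ref{th:RSZ} shows that only $T^{O(1)}N^{11/6}$ blocks have four points on one of them. Every other block has $O(T)$ edges inside nonlinear components. This proves the bound.

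\parag{Step 4: cross ratios are constant.}
By Step 3, half of the blocks have $O(T)$ edges. Let $\beta$ be one of them. Suppose that at least half of its quadruples have nonconstant cross ratio. Each such cross ratio has a zero, which by \eqref{eq:cross} lies in $S$ unless the quadruple contains an edge. So for some $v\in S$, a fraction $\Omega(1/h)$ of the quadruples have exactly two points in some ball.

It follows that some ball $B_0$ at $v$ has $|\beta\cap B_0|,|\beta\setminus B_0|\gtrsim T/h$. Indeed, suppose that every ball contains less than a fraction $\eta$, or more than a fraction $1-\eta$, of $\beta$. Then a quadruple as above has two points in one maximal ball of the first kind, or two points outside the smallest ball of the second kind. This has probability $O(\eta)$.

Choose $p,p'$ uniformly in $\beta\cap B_0$ and $r,r'$ uniformly in $\beta\setminus B_0$, all independently. Let $X$ be the sum of the products in \eqref{eq:cross} over all places in $S$ and all balls of depth at most $2h$. Distinct points have $d\le2h$, so this range includes $B_0$. Therefore
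\[
\mathbb EX=\sum_B\bigl(\Pr[p\in B]-\Pr[r\in B]\bigr)^2\ge1.
\]
Always $|X|\lesssim h^2$. If the four points are distinct and contain no edge, then $X=\sum_vv(\chi)=0$. The remaining event has probability $O(h^2/T)$. Hence $1\lesssim h^4/T=1/h$, a contradiction.

So there are three points of $\beta$ whose cross ratio with half of the other points is constant. Keep only these points of $\beta$. All their cross ratios are constant, and so lie in $\Xi_N$. Doing this in every such block of every panel proves the lemma.
\end{proof}

\begin{proposition}\label{prop:field}
Every dense system in $\RR^2$ has a regular subsystem with the following properties, for a number field $K\subset\RR$ and constants $R_0,C$ that depend only on the implied constants.
\begin{itemize}
\item[(a)] In suitable projective coordinates, all its points and lines are defined over $K$ and have logarithmic Weil height $(\log N)^{O(1)}$.
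\item[(b)] For $k\ge1$, the cross ratios on every $k$-line-run lie in $K$ and have logarithmic Weil height at most $C^k$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $b$ be a large constant, let $R=R_0$ be much larger, and let $N_1\ge e^R$ be a larger constant still. Apply Lemma~\ref{lem:cells}(b) with parameter $N_1$, and prune so that all runs have $\Omega(N_1)$ flags. By (S1), each nonempty cell has $\Theta(N_1^4)$ flags. By (S2), it is dense at scale $N_1$ once points and lines of too high degree are removed. Apply Lemma~\ref{lem:algebraic} in every cell. We obtain a dense system $\Phi_1$ and $O(N^4/R)$ cuts, with constants independent of $R$, such that all cross ratios on line-runs lie in $\Xi=\Xi_{N_1}$. Put $K=\QQ(\Xi)$.

We will cover half of $\Phi_1$ by disjoint seeds, each projectively equivalent to a member of a fixed finite list of systems over $K$. The proposition then follows from Lemma~\ref{lem:ruler}, since a round changes a bound $h$ on logarithmic heights into $2h+O(1)$.

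Add the cuts defining the $0$-runs of $\Phi_1$, and shorten all line-runs to at most $R$ flags. Suppose that half of $\Phi_1$ is still uncovered. Pruning the uncovered part, we find a nonempty system $\Psi$ inside one $0$-cell in which all runs have $\Omega(R)$ flags. It has $O(R^3)$ points and $O(R^3)$ line-runs. It suffices to find a seed of the required kind in $\Psi$.

Apply \eqref{eq:split} with $r=R/b$ to the dual graph of $\Psi$, which has $Q\lesssim R^6$. This makes $O(R^4/b)$ cuts. After pruning we get a subsystem $\Psi'$ with $O(b^2R)$ line-runs, each with $\Omega(R)$ flags, in which all points have degree $\Omega(b)$. By (S1) it has $\Omega(R^2b)$ points, so half of them have degree $O(b)$. Join two runs if they meet at one of these points. This graph has $\Omega(R^2)$ edge-disjoint copies of $K_4$, and hence $\Omega_b(R^4)$ copies in all. Only $O_b(R^3)$ copies contain three concurrent runs. So there are adjacent runs $\ell_1,\ell_2$ such that $\Omega_b(R)$ runs $\ell_3$ belong to a copy $\{\ell_1,\ell_2,\ell_3,\ell_4\}$ with no three concurrent.

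Choose two points on each of $\ell_1,\ell_2$, other than $\ell_1\cap\ell_2$, and send them to the standard projective frame. Call them \emph{determined}. Recursively, call a point of $\Psi$ determined if it is the intersection of two lines spanned by determined points, or if it lies on a run with three determined points. The determined points have coordinates in a finite subset of $K$ depending only on $R$ and $\Xi$. Call a run determined if all its points are. Then $\ell_1$ and $\ell_2$ are determined. So is each $\ell_3$ above, because $\ell_3\cap\ell_1$, $\ell_3\cap\ell_2$ and $\ell_3\cap\ell_4$ are. This gives $\Omega_b(R^2)$ flags of $\Psi'$ at determined points.

An undetermined run has at most two determined points, and $\Psi'$ has only $O(b^2R)$ runs. So most flags of $\Psi'$ at determined points are on determined runs. By (S1) there are $\Omega(R^2b)$ determined points, with a constant independent of $b$. In $\Psi$ these points carry $\Omega(R^3b)$ flags, while $\Psi$ has $O(R^3)$ runs. As $b$ is large, the same argument shows that the determined runs of $\Psi$ carry $\Omega(R^4)$ flags. These flags form the seed.
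\end{proof}

\section{Linear relations}\label{sec:linear}

In this section $\Phi$ is a regular system satisfying both Proposition~\ref{prop:field} and \eqref{eq:global}. We let $h=(\log N)^{O(1)}$, with $h\geq\log N$, bound its logarithmic heights. Our goal is the following.

\begin{proposition}\label{prop:linear}
For every constant $T$ there is a finite set $\Gamma\subset K^\times$, independent of $N$, with the following property. There are a subsystem with half of the flags of $\Phi$, a set of $O(N^4/T)$ cuts, and representatives $x_p\in K^3$ of the points, such that any three distinct points on a line-run satisfy
\[
x_{p_3}=\alpha x_{p_1}+\alpha' x_{p_2}\qquad\text{with }\alpha,\alpha'\in\Gamma.
\]
\end{proposition}

A set $\beta$ of at least four collinear points is \emph{separated} at a finite place $v$ if all its cross ratios are units at $v$. By \eqref{eq:cross}, for any lattice, a ball then contains at most one point of $\beta$ or all but at most one. Call $p\in\beta$ \emph{exceptional} if some ball contains $\beta\setminus\{p\}$ but not $p$. There is at most one exceptional point, and $d$ is constant on pairs of the other points.

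Suppose that a subset $U$ of a panel $\Pi$ contains at most one point, or all but at most one point, of each block. The panel has $O(w|\Pi|N/T)$ blocks, so \eqref{eq:expand} gives
\begin{equation}\label{eq:dich}
\min(|U|,|\Pi\setminus U|)\lesssim w^3|\Pi|/T.
\end{equation}

\begin{lemma}\label{lem:light}
Every finite place of $K$ whose residue characteristic exceeds a suitable constant has a light lattice.
\end{lemma}

\begin{proof}
We begin with a descent. \emph{If 90\% of the triples in a finite point set are noncollinear, then for some lattice no reduced line contains 90\% of the points.} Indeed, if there is such a line, pass to the sublattice of vectors reducing into it. The valuation of the determinant of three primitive representatives changes by $-1$ plus the number of them that are off the line. So the sum of these valuations over noncollinear triples decreases. It is a nonnegative integer, so the process stops.

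Let $w$ be a large constant and $T=R_k$ a much larger one. Form panels whose blocks lie in $k$-runs. By Proposition~\ref{prop:field}(b), all blocks are separated at every place $v$ of large enough residue characteristic. Fix such a place and a panel $\Pi$. Counting blocks shows that any line contains $O(w^2|\Pi|/T)$ points of $\Pi$, so the descent gives a lattice $M_\Pi$. The points of a block that reduce into a given line are the whole block or lie in one class. By \eqref{eq:dich}, every reduced line for $M_\Pi$ contains $O(w^3TN)$ points of $\Pi$.

Call a maximal set of congruent lines through a point a \emph{fan}. We claim that, for $M_\Pi$, at most $|\Pi|N/w$ flags of the panel lie in fans of size at least $N/w$. There are $O(w|\Pi|)$ such fans and $O(w|\Pi|N/T)$ blocks. If the claim fails, pruning leaves a nonempty system with $\Omega(N/w^2)$ flags in each fan and $\Omega(T/w^2)$ in each block. Restricting to the lines with one reduction preserves these bounds. Then (S1) gives $\Omega(T^2N/w^6)$ points on a reduced line, a contradiction.

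Now take any lattice $M$ and any reduced point $o$. Let $\lines_o$ be the set of lines whose reduction passes through $o$. At each point $p$, the lines of $\lines_o$ are all the lines through $p$ or one fan for $M$. Diagonalize the two rank two lattices that $M$ and $M_\Pi$ induce on the pencil at $p$. This shows that a fan for $M$ lies in one fan for $M_\Pi$, or contains all of them but one. By the claim, and counting the flags deleted in forming the panels, the left side of \eqref{eq:global} for $\lines_1=\lines_o$ is $O(N^4/w)$. Thus $\lines_o$ or its complement has $O(N^3/w)$ lines. The dual descent gives a lattice for which the second case never occurs. For large $w$ this lattice is light.
\end{proof}

\begin{lemma}\label{lem:except}
Form panels with a large $T$ and $w=T^{0.01}$. Let $v$ have residue characteristic $q$, with $T\le q\le N^{1/4}$, and suppose that all blocks are separated at $v$. For a light lattice, only $O(N^4/(q\sqrt T))$ blocks have an exceptional point.
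\end{lemma}

\begin{proof}
By Lemma~\ref{lem:gap}, a class has $O(N^3/q^2)$ lines. Applying (S2) to each class, the number of flags of $\Phi$ in fans of size at least $k$ is
\begin{equation}\label{eq:fans}
O(N^6/(q^2k^2)+N^3).
\end{equation}
Summing over dyadic $k\ge N/q$, and bounding smaller fans trivially, we see that $O(N^5/q)$ pairs of flags share a fan. Note also that if $p$ lies outside a ball $B$, then all lines joining $p$ to points of $B$ are congruent.

Fix a panel $\Pi$ and intersect all balls with it. By \eqref{eq:dich}, each ball is \emph{small}, with $O(w^3|\Pi|/T)$ points, or \emph{large}, with a complement of that size. Let $U$ be a small ball or the complement of a large one. By (S2), the blocks with two points in $U$ have $O(w^2|U|^2/T^2+|U|)=O(|U|w^5N/T)$ flags at $U$. Therefore
\begin{equation}\label{eq:once}
\text{at least $|U|N/(2w)$ blocks meet $U$ in exactly one point.}
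\end{equation}

Let $B$ be a maximal small ball with $|B|>T^2$. The blocks in \eqref{eq:once} have $\Omega(|B|NT/w^2)$ flags at points outside $B$. By Cauchy--Schwarz, $\Omega(|B|^2N/w^4)$ pairs of these flags share a point, and hence share a fan. A pair arises from at most $T$ balls, since a block has at most $T$ points. Summing over all panels and all maximal small balls,
\[
\sum|B|^2\lesssim w^4TN^4/q+T^2N^3.
\]
A block with all but one of its points in a small ball uses $\Omega(T^2/w^2)$ of the pairs counted on the left. So there are $O(w^6N^4/(Tq)+w^2N^3)$ such blocks.

The large balls in $\Pi$ form a chain. Let $U$ be the complement of the smallest one, if there is one. Every point that is exceptional because of a large ball lies in $U$. By \eqref{eq:once}, $\Omega(|U|/w)$ points of $U$ have a fan of size at least $N/(4w)$. By \eqref{eq:fans}, the sum of $|U|$ over all panels is $O(w^4N^3/q^2+w^2N^2)$. These points lie in $O(w^4N^4/q^2+w^2N^3)$ blocks. Both counts are within the stated bound.
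\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
We treat each place at the scale that suits it. Put $q_k=\exp(C_1^k)$ for a large constant $C_1$. Then $q_k\ge R_k$, and by Proposition~\ref{prop:field}(b) the $k$-line-runs are separated at all places of residue characteristic at least $q_k$. Let $k_0$ be a large constant with $R_{k_0}\ge T$, and let $k_1$ be the least index with $R_{k_1}\ge h^2$. Then $q_{k_1}\le\exp((\log\log N)^{O(1)})\le N^{1/4}$.

Let $S$ consist of the infinite places and those of residue characteristic below $q_{k_0}$. Taking $k_0$ large, we may assume that Lemma~\ref{lem:light} applies outside $S$ and that the $S$-integers form a principal ideal domain. There are three kinds of places.

\emph{Residue characteristic $q\in[q_k,q_{k+1})$, with $k_0\le k<k_1$.} For each $k$, form panels with parameters $R_k$ and $R_k^{0.01}$ whose blocks lie in $k$-runs. At each place in this range choose a light lattice, and delete the exceptional flag of every block that has one. By Mertens' theorem, $\sum1/q=O(1)$ over the primes in the range. So by Lemma~\ref{lem:except} we lose $O(N^4R_k^{-0.01})$ flags for this $k$. The total is small when $k_0$ is large.

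\emph{Residue characteristic at least $q_{k_1}$.} Use the standard lattice. Delete the $k_1$-line-runs with fewer than four points, and the exceptional flags of the others. If a run has an exceptional point at $v$, then two of its first three points are congruent at $v$. This happens at $O(h)$ places, so we lose $O(hN^4/R_{k_1})=o(N^4)$ flags.

\emph{Places in $S$.} Use the standard norm, and put $\delta_v(p,p')=\|x\wedge x'\|_v/(\|x\|_v\|x'\|_v)$. Choose a constant $k_2\ge k_0$ with $R_{k_2}$ much larger than $|S|$. The cross ratios on $k_2$-line-runs lie in a finite set. So each such run is the image, under a linear map $g:K^2\to K^3$, of one of finitely many finite sets of pairwise independent vectors $u$. At a given $v$, all but at most one of them have $\|gu\|_v\approx\|g\|_v$, and $\delta_v$ is constant up to a bounded factor on pairs of these. Delete the remaining flag. We lose $O(|S|N^4/R_{k_2})$ flags.

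More than half of $\Phi$ survives, and we have used $O(N^4/T)$ cuts in all. From here on constants may depend on $T$. Choose $x_p$ primitive in the chosen lattice at each $v\notin S$. Multiply it by an $S$-unit so that the numbers $\|x_p\|_v$, for $v\in S$, are comparable to each other. If $x_{p_3}=\alpha x_{p_1}+\alpha'x_{p_2}$ on a final run, then
\[
x_{p_3}\wedge x_{p_2}=\alpha\,x_{p_1}\wedge x_{p_2}.
\]
For $v\notin S$ none of the three points is exceptional, so $\alpha$ is a unit at $v$. For $v\in S$ we get $|\alpha|_v\approx\|x_{p_3}\|_v/\|x_{p_1}\|_v$. These numbers are comparable to each other, so by the product formula they are all $\Theta(1)$. Hence $\alpha$ lies in a finite set, and by symmetry so does $\alpha'$.
\end{proof}

\section{The inverse theorem}\label{sec:proof}

In this section we prove Theorem~\ref{th:main}. It is trivial for bounded $n$. For large $n$, it follows by applying the next statement repeatedly to the incidences not yet covered.

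\begin{theorem}
A system in $\RR^2$ with at most $N^3$ points, at most $N^3$ lines and $\Omega(N^4)$ flags shares $\Omega(N^4)$ flags with a projective image of a box of size $O(N^3)$. The field of the box belongs to a finite list depending only on the implied constant.
\end{theorem}

\begin{proof}
By (S2), removing points and lines of too high degree leaves a dense system. Apply Proposition~\ref{prop:field}, and pass to a regular subsystem $\Phi$ satisfying \eqref{eq:global}. Let $T$ be a large constant. In this proof, constants may depend on $T$, except in bounds where $T$ appears explicitly.

\parag{Step 1: choosing a panel.}
Call the first and last tenth of the flags on a line its \emph{ends}. Divide the interval spanned by its other points into $\lceil N/T\rceil$ equal parts. This takes $O(N^4/T)$ cuts. Take the subsystem and the cuts of Proposition~\ref{prop:linear}, delete the ends, and apply Lemma~\ref{lem:panels} with a constant $w$ independent of $T$. Fix one panel $\Pi$. For any two points $p,p'$ of a block, all points $r$ in one of the ends of its line satisfy
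\begin{equation}\label{eq:far}
|r-p|\ge\frac N{2T}\,|p'-p|
\end{equation}
in the original Euclidean plane.

\parag{Step 2: small doubling.}
Let $A=\{x_p:p\in\Pi\}$, so that $|A|\approx N$. Some pair $(\alpha,\alpha')$ occurs for $\Omega(N^2)$ triples, so $A$ has additive energy $\Omega(N^3)$. By the Balog--Szemer\'edi--Gowers theorem there is $A_1\subset A$ with $|A_1|\approx|A_1+A_1|\approx N$. We extend this to all of $A$.

Join two points of $\Pi$ if they share a block. This graph has minimum degree $\Omega(N)$. By \eqref{eq:expand}, if $|U|\gtrsim N$ then a positive fraction of $\Pi\setminus U$ has $\Omega(N)$ neighbors in $U$. Starting from the neighbors of a point, this exhausts $\Pi$ in $O(1)$ steps. So any $p,p'$ are joined by $\Omega(N^{j-1})$ walks of some length $j=O(1)$.

For each edge of such a walk, choose a third point on its block and write down the linear relation. Combining these relations gives
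\[
x_p-\gamma x_{p'}=\gamma_1z_1+\dots+\gamma_jz_j,\qquad z_i\in A,
\]
with $\gamma,\gamma_i$ in a fixed finite set. Given $p$, a tuple $(z_i)$ comes from $O(1)$ walks. Let $E$ be the set of vectors with $\Omega(N^{j-1})$ representations as on the right side, for some $j=O(1)$. Then $|E|\lesssim N$, and for all $p,p'$ we have $x_p-\gamma x_{p'}\in E$ for some $\gamma$.

For each $p$, choose $\gamma_p$ such that $(x_p-\gamma_pA_1)\cap E$ has $\Omega(N)$ elements. For each value of $\gamma_p$, a maximal disjoint family of these sets has bounded size. Hence the vectors $x_p/\gamma_p$ lie in $O(1)$ translates of $A_1-A_1$. Replace $x_p$ by $x_p/\gamma_p$. The coefficients of the relations still lie in a finite set, and now $|A+A|\lesssim N$.

\parag{Step 3: lifting.}
Call $(\alpha,\alpha')$ \emph{popular} if it occurs for at least $\eta N^2$ triples, where $\eta$ is a small constant. Delete the blocks containing an unpopular triple. For small $\eta$, half of the points keep half of their blocks. A popular pair gives $A$ and $\alpha A$ common energy $\Omega(N^3)$, so $|A+\alpha A|\lesssim N$, and likewise for $\alpha'$. By the Pl\"unnecke--Ruzsa inequalities, this property is preserved by field operations on the coefficient.

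Let $K_0\subset K$ be the field generated by the popular pairs, with ring of integers $\OO$ and integral basis $\omega_1=1,\omega_2,\dots,\omega_d$. Then $\bigcup\omega_iA$ has bounded doubling. Apply Theorem~\ref{th:freiman} to it with a large $s$, and extend $\psi$ to $\QQ^r$.

The space $\mathrm{Hom}_\QQ(K_0,\QQ^r)$ is a $K_0$-vector space under $(\gamma u)(\omega)=u(\gamma\omega)$. Define an element $u_p$ of it by letting $u_p(\omega_i)$ be the preimage of $\omega_ix_p$ in $Q\cap\ZZ^r$. On the span of the $u_p$, the map $\pi(u)=\psi(u(1))$ is $K_0$-linear and sends $u_p$ to $x_p$. Take a popular relation, clear its denominators, and multiply it by $\omega_i$. This gives a bounded integer relation among the vectors $\omega_jx_p$. Since $\psi$ is injective on $sQ\cap\ZZ^r$, the popular relations hold for the $u_p$ as well. So every remaining block lifts to a line.

Extend scalars to $\RR$ and project generically to three dimensions. There are $O(TN^2)$ lifted lines, and $\Omega(T^2N)$ points lie on at least $N/(2w)$ of them. Theorem~\ref{th:GK} gives
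\[
T^2N\lesssim T^{3/2}N+TB/N+TN,
\]
where $B$ is the largest number of coplanar lifted lines. For large $T$ we get $B\gtrsim TN^2$. The plane of these $B$ lines is spanned by lifted points, so it comes from a three-dimensional $K_0$-space $W$. The images of these lines are not all equal, because one line carries only $O(N)$ blocks. Hence $\pi$ maps a basis of $W$ to a basis of $\RR^3$. After a projective transformation we may identify $W$ with $K_0^3\subset\RR^3$. The $B$ lines give a set $\lines'$ of $\Omega(TN^2)$ distinct lines of $\Phi$. On each of them fix two points $p,p'$ of a block with $u_p,u_{p'}\in W$.

\parag{Step 4: a height adapted to the panel.}
Let $M=\{u\in W:u(\OO)\subset\ZZ^r\}$, which is an $\OO$-lattice. On $W\otimes_\QQ\RR$ consider the norm whose unit ball is $\{u:u(\omega_i)\in Q\text{ for all }i\}$. Multiplication by a bounded element of $K_0\otimes\RR$ is a bounded operator for this norm. By John's theorem, the norm is therefore equivalent to a maximum of Hermitian norms over the embeddings of $K_0$. These data define a twisted height $H$.

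The map $u\mapsto u(1)$ is injective on $W$, so the unit ball contains $O(N)$ points of $M$. A symmetric convex body contains $\Omega(\text{volume}/\text{covolume})$ lattice points, so $\Delta\gtrsim1/N$. Thus $H(p)\lesssim N^{1/3}$ whenever $u_p\in W$. By Lemma~\ref{lem:heights}(a), the lines of $\lines'$ satisfy
\[
H(\ell)\lesssim\delta(p,p')N^{2/3}.
\]
By Lemma~\ref{lem:heights}(b), those with $\delta(p,p')\le\delta_0$ number $O(\delta_0^3N^2)$ or are concurrent. In the second case there are at most $|\Pi|$ of them. Discarding them for a small constant $\delta_0$, we may assume that $\delta(p,p')\gtrsim1$ throughout $\lines'$.

\parag{Step 5: from the panel to the whole system.}
Let $\|\cdot\|$ be the norm at the embedding $K_0\subset\RR$, and let $f$ be a linear form of norm one defining the original line at infinity. Call the flags $(r,\ell)$ given by \eqref{eq:far}, for $\ell\in\lines'$, \emph{far}. Represent points by vectors with $f=1$, which have norm at least one. For a far flag we have $r=p+t(p'-p)$ with $|t|\gtrsim N$, so
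\[
\|r\|\ge|t|\,\delta(p,p')\,\|p'\|\gtrsim N.
\]
Replace the norm at this embedding by $(\|x\|^2+N^2f(x)^2)^{1/2}$, and call the new height $H'$. This multiplies $\Delta$ by $\Theta(N)$, and changes the norm of each such $r$ by a bounded factor. So $H'(r)\approx N^{-1/3}H(r)$ whenever $r$ is defined over $K_0$.

There are $\Omega(TN^3)$ far flags and at most $N^3$ points. For large $T$, at least $N^3$ far flags are at points with two or more far flags. A point $r$ with $k\ge2$ far flags is defined over $K_0$. By the dual of Lemma~\ref{lem:heights}(b) it has $H(r)\lesssim N^{4/3}/k$, and hence
\[
H'(r)\lesssim N/k.
\]
By Lemma~\ref{lem:heights}(b), the points with between $k$ and $2k$ far flags carry $O(N^3/k^2)$ of them, unless they are collinear, in which case they carry $O(N^2)$. Summing over dyadic $k$, we find $\Omega(N^3)$ far flags at points with $2\le k=O(1)$. Therefore $\Omega(N^3)$ points of $\Phi$ have $H'\lesssim N$.

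Since $\Phi$ is regular, these points carry $\Omega(N^4)$ flags. Half of these flags are on lines containing $\Omega(N)$ such points, and these lines have $H'\lesssim N^2/N=N$ by Lemma~\ref{lem:heights}(b). Lemma~\ref{lem:heights}(c) now gives these points and lines coordinates in $\OO(a_i)$ and $\OO(b_i)$, where $a_i=CNt_i$ and $b_i=CN/t_i$. The points are not collinear and the lines are not concurrent, so $a_i,b_i\ge1$. This is a box of size $(CN)^3$ over $K_0$, which is one of the finitely many subfields of $K$.
\end{proof}

\section{Sharpness of boxes and an application}

In this section we prove Theorem~\ref{th:box} and Corollary~\ref{cor:lines}. We order the sides of a box so that $a_1\ge a_2\ge a_3$.

\vspace{2mm}\noindent{\bf Theorem \ref{th:box}.} \emph{For fixed $K$ and large $m$, every box of size $m$ over $K$ has $O(m)$ points, $O(m)$ lines and $\Omega(m^{4/3})$ incidences.}

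\begin{proof}
The upper bounds hold since $a_1a_2a_3=b_1b_2b_3=m$. Note that $a_1,a_2,b_2,b_3\ge m^{1/6}$. Fix a small constant $\eta$. Choose $x_3\in\OO(\eta a_3)$ with all conjugates of absolute value at least $\frac12(\eta a_3)^{1/d}$. If $a_3$ is below a large constant, take $x_3=1$ instead. Choose $y_1$ in the same way, with $b_1$ in place of $a_3$. For a much smaller constant $\eta'$, choose $x_2\in\OO(\eta'a_2)$ and $y_2\in\OO(\eta'b_2)$. By the usual sieve for coprimality, in a positive proportion of these choices each of the pairs $(x_3,y_1)$, $(x_3,x_2)$, $(y_1,y_2)$ generates the unit ideal.

For such a choice, $y_3=-(x_1y_1+x_2y_2)/x_3$ is integral when $x_1$ lies in one residue class modulo $x_3$. Since $a_1/a_3=b_3/b_1\ge1$ and $\eta$ is small, this class has $\Omega(a_1/a_3)$ elements $x_1\in\OO(a_1)$ for which $y_3\in\OO(b_3)$. We obtain
\[
\Omega(a_3b_1\cdot a_2b_2\cdot a_1/a_3)=\Omega(m^{4/3})
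\]
solutions of $x\cdot y=0$ in primitive vectors. A flag determines these vectors up to units. The conditions on the conjugates of $x_3$ and $y_1$ leave $O(1)$ choices of units.
\end{proof}

\noindent{\bf Corollary \ref{cor:lines}.} \emph{If $n$ points and $n$ lines in $\RR^2$ have $\Omega(n^{4/3})$ incidences, then $\Omega(n)$ of the points can be covered by $O(\sqrt n)$ lines.}

\begin{proof}
By Theorem~\ref{th:main}, a projective image of a box of size $m=O(n)$ contains $\Omega(n^{4/3})$ of the incidences, and hence $\Omega(n)$ of the points. It suffices to cover the points of the box by $O(\sqrt m)$ lines. If $a_1\ge\sqrt m$, use the $O(a_2a_3)$ lines on which $x_2:x_3$ is constant. Otherwise let $Y=\prod_i\OO(C\sqrt m/a_i)$, which has $\Theta(C^3\sqrt m)$ elements. For a point $x$ of the box, the product $x\cdot y$ takes $O(C\sqrt m)$ values on $Y$. For a large constant $C$ two of them coincide, so $x$ lies on a line with coordinates in $Y-Y$. There are $O(\sqrt m)$ such lines.
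\end{proof}

\end{document}
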